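\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[hmargin=1in, vmargin=1.2in]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks

\title[Complex powers of operators with subanalytic coefficients]{Complex powers and heat kernel expansions for elliptic operators with subanalytic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Schr\"odinger operator with a continuous subanalytic metric and a subcritical subanalytic potential, on a compact subanalytic $\mathcal C^1$ manifold with boundary, has a complete heat trace expansion in rational powers and logarithms. Consequently, the trace of its complex powers is meromorphic in the whole plane. We apply this to many-body Coulomb Hamiltonians, for which we show that the exponents are half-integers and compute the first logarithmic term.
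\end{abstract}
\maketitle

\section{Introduction}

The meromorphic continuation of traces of complex powers and the small time expansion of the heat trace have a long history for operators with smooth coefficients; we recall only \cite{MP}, \cite{MS}, \cite{Seeley1}, \cite{Seeley2}, \cite{Greiner}. Without smoothness, the known results are of two kinds. Under a finite regularity assumption one obtains finitely many terms; see \cite{Brown} for Lipschitz domains and \cite{CR}, \cite{SZ}, \cite{Smith} for bounded potentials. Smith and Zworski \cite{SZ} and Smith \cite{Smith} show, moreover, that the expansion keeps its classical form to all orders only if the potential is smooth. On the other hand, one obtains complete expansions, with logarithms, when the singularities follow a prescribed model. This covers cones and regular singular operators \cite{Cheeger}, \cite{Callias}, \cite{BS}, algebraic curves \cite{BL} and iterated cone-edge metrics \cite{HLV}.

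These results leave open whether a complete expansion exists when the coefficients are given by algebraic or analytic formulae, but their singularities are otherwise arbitrary. The basic example is the $N$-body Coulomb Hamiltonian, whose potential is singular along a family of intersecting planes. We know of no earlier proof of a complete expansion for it, even for two electrons and one nucleus.

In this article we answer the question positively for all singularities that are subcritical with respect to scaling. The manifold and its boundary are only of class $\mathcal C^1$, the metric is only continuous and the potential may be unbounded. All the data are subanalytic, and there is no condition on the dimension or on the geometry of the singular set. We construct no calculus adapted to the singularities. Instead, we observe that subanalyticity enters twice in the parametrix method of Levi (see \cite{Friedman}, and \cite{Zhang} for drifts in Kato classes). First, it bounds the gradient of a continuous coefficient well enough that each step of the iteration gains a fixed power of time. Second, it makes each single step a Laplace integral with subanalytic phase and amplitude. Such integrals have complete expansions by the integration theorem of Comte, Lion and Rolin \cite{LR}, \cite{CLR}. For analytic data, this way of obtaining meromorphic continuations goes back to Bernstein and Gelfand \cite{BG} and Atiyah \cite{Atiyah}.

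The result applies, for instance, to the Dirichlet and Neumann Laplacians on the sets $\{|x_1|^p+\dots+|x_d|^p<1\}$ with rational $p>1$, and on the outer parallel bodies of convex polytopes. It also applies to the Laplace--Beltrami operators on the boundaries of these sets, and to every atom or molecule in a periodic or rectangular box.

The article is organised as follows. Section \ref{sec2} collects the facts on subanalytic functions that we use. In Section \ref{sec3} we introduce the class of operators and represent their heat kernels by convergent series. Section \ref{sec4} contains the main result, Theorem \ref{main}, which treats traces, equivariant traces, heat contents and pointwise values at once.

In Section \ref{sec5} we turn to $N$ electrons in the field of fixed nuclei on a flat torus. Theorem \ref{coulomb} shows that only half-integer exponents occur and identifies the first logarithmic term. This term is the $N$-body counterpart of a two-body logarithm familiar from the virial expansion of plasmas (see \cite{BM}). It implies that the zeta function of helium has a pole at the origin.

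Finally, we point out what is not done here. In the general case our proof gives no formula for the exponents, and it does not cover arbitrary corners or potentials of critical, inverse square strength.

\section{Preliminaries}\label{sec2}

The letters $C$ and $c$ denote positive constants which may change from line to line, $B(x,r)$ is a Euclidean ball and $\mathrm B(\cdot,\cdot)$ is the Beta function. Repeated indices $i,j$ are summed.

Throughout, \emph{subanalytic} means globally subanalytic, that is, definable in the structure $\RR_{\mathrm{an}}$. Semialgebraic functions are subanalytic, and so are restrictions of real analytic functions to compact boxes. We use the following standard facts; see \cite{BiM}, \cite{DM}.
\begin{itemize}
\item[$(S.1)$] Subanalytic functions are stable under algebraic operations, rational powers, composition and piecewise definition. Their partial derivatives, extended by zero where they do not exist, are subanalytic.
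\item[$(S.2)$] A continuous subanalytic function on a compact set is H\"older continuous.
\item[$(S.3)$] For a subanalytic function $h$ on a box there is an integer $n$ such that each segment parallel to a coordinate axis splits into at most $n$ intervals, in the interior of which $h$ is $\mathcal C^1$ and monotone.
\item[$(S.4)$] For small $u>0$, a subanalytic function of one variable is a convergent series in some root $u^{1/n}$, with finitely many negative powers.
\end{itemize}

\begin{proposition}[\cite{CLR}; see also \cite{CM}]\label{integr}
Let $f(u,w)$ be subanalytic on $(0,\infty)\times\RR^m$ and integrable in $w$ for every $u$. Then $u\mapsto\int f(u,w)\,dw$ is a finite sum of finite products of subanalytic functions and logarithms of positive subanalytic functions.
\end{proposition}

\begin{lemma}\label{grad}
Let $h$ be subanalytic and H\"older continuous of order $\alpha$ on a compact box $Q\subseteq\RR^d$. Then $h\in W^{1,1}(Q)$ and
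\[
\int_{Q\cap B(x,r)}|\nabla h|\leq Cr^{d-1+\alpha},\quad x\in\RR^d,\ r>0.
\]
\end{lemma}

\begin{proof}
By $(S.3)$, $h$ is absolutely continuous on every segment parallel to an axis. Its variation on such a segment of length at most $2r$ is bounded by $Cnr^\alpha$. Integrate this bound over the remaining $d-1$ variables.
\end{proof}

\begin{definition}
A function $\Theta$ has a \emph{rational expansion} if there are rational numbers $r_0<r_1<\dots$, tending to infinity, and polynomials $Q_j$ such that
\[
\Theta(t)=\sum_{j<J}t^{r_j}Q_j(\log t)+O(t^r),\quad t\to0^+,
\]
for every $J$ and every $r<r_J$. We then write $\Theta(t)\sim\sum_jt^{r_j}Q_j(\log t)$.
\end{definition}

The non-zero terms of such an expansion are unique. Hence, if for every $r$ a function differs by $O(t^r)$ from one with a rational expansion, then it has a rational expansion itself.

Fix $\eta\in\mathcal C^\infty([0,\infty))$ which equals $1$ near $0$ and is supported in $[0,1)$. If $\Theta$ is continuous on $(0,1]$ and has a rational expansion, termwise integration shows that
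\begin{equation}\label{mellin}
\mathcal M\Theta(z)=\int_0^\infty t^{z-1}\eta(t)\Theta(t)\,dt
\end{equation}
extends meromorphically to $\CC$. Its poles are exactly the points $-r_j$ with $Q_j\neq0$, and they have order $1+\deg Q_j$.

\begin{lemma}\label{laplace}
Let $f$ and $\Phi\geq0$ be subanalytic on $\RR^m$, with $fe^{-\Phi}\in L^1(\RR^m)$. Then $I(t)=\int fe^{-\Phi/t}\,dw$ has a rational expansion.
\end{lemma}

\begin{proof}
Put $F(u)=\int_{\{\Phi\leq u\}}f\,dw$, $u>0$. Then $|F(u)|\leq Ce^u$ and, by Fubini's theorem,
\[
I(t)=t^{-1}\int_0^\infty e^{-u/t}F(u)\,du,\quad 0<t<1.
\]
By $(S.4)$, the logarithm of a positive subanalytic function is, for small $u$, a multiple of $\log u$ plus a convergent series in a root of $u$. Hence Proposition \ref{integr} gives
\[
F(u)=\sum_{l\leq L}F_l(u)(\log u)^l,\quad 0<u\leq u_0,
\]
where the $F_l$ are convergent series in some $u^{1/n}$. No negative powers occur, since $F$ is bounded near $0$. The range $u\geq u_0$ contributes $O(e^{-c/t})$ to $I(t)$. It remains to truncate the series and to use
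\[
t^{-1}\int_0^\infty e^{-u/t}u^r(\log u)^l\,du=\partial_r^l\big(\Gamma(r+1)t^r\big).\qedhere
\]
\end{proof}

\section{The heat parametrix}\label{sec3}

\subsection{The class of operators}\label{class}

Let $M\subseteq\RR^D$ be a compact subanalytic set which is a $\mathcal C^1$ submanifold of dimension $d\geq1$, with possibly empty boundary. Near each of its points, $M$ projects diffeomorphically into its tangent plane. At a boundary point the image lies on one side of the graph of a subanalytic $\mathcal C^1$ function, which we may subtract from the last coordinate. Thus we can fix the following finitely many objects.
\begin{itemize}
\item[$-$] Compact boxes $Q_a\subseteq\{x_d\geq0\}$, identified with subsets of $M$ by subanalytic bi-Lipschitz $\mathcal C^1$ charts, with $Q_a\cap\partial M=Q_a\cap\{x_d=0\}$.
\item[$-$] A partition of $M$ into subanalytic sets $M_a\subseteq Q_a$.
\item[$-$] Piecewise polynomial functions $\chi_a\in\mathcal C^2(Q_a)$ which equal $1$ near $\overline{M_a}$ and vanish near those faces of $Q_a$ that are not contained in $\{x_d=0\}$.
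\end{itemize}

We consider a Riemannian metric $g$ and a real potential $V$ on $M$ which satisfy the following conditions.
\begin{itemize}
\item[$(I)$] The coefficients $g_{ij}$ are continuous and subanalytic in each chart.
\item[$(II)$] $V$ is subanalytic and there is $\delta>0$ such that
\[
\int_{M\cap B(x,r)}|V|\,d\mu\leq Cr^{d-2+\delta},\quad x\in\RR^D,\ 0<r\leq1.
\]
\end{itemize}
Here $d\mu=\rho\,dx$, with $\rho=(\det g_{ij})^{1/2}$, is the Riemannian measure. By $(S.2)$ we may fix $0<\varepsilon\leq1/2$ such that $2\varepsilon\leq\delta$ and all $g^{ij}$ and $\rho g^{ij}$ are H\"older continuous of order $2\varepsilon$.

Condition $(II)$ places $V$ in the Kato class, so $V$ is infinitesimally form bounded (see \cite{Simon}). Therefore the form
\[
\mathfrak h(u,v)=\int_M\big(g^{ij}\partial_iu\,\partial_jv+Vuv\big)\,d\mu,
\]
on $H^1_0(M)$ in the Dirichlet case and on $H^1(M)$ in the Neumann case, defines a self-adjoint operator $P$ with compact resolvent. Let $\lambda_1\leq\lambda_2\leq\dots$ be its eigenvalues and $\phi_1,\phi_2,\dots$ a corresponding real orthonormal basis.

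Every $\phi_j$ is continuous on $M$. Indeed, by \cite{CFG}, weak solutions of $-\operatorname{div}(A\nabla u)+Wu=0$ in dimension at least $3$ are continuous when $A$ is symmetric, bounded, measurable and uniformly elliptic and $W$ is in the Kato class. At the boundary we apply this after an odd or even reflection, and for $d\leq2$ after adding dummy variables. We put
\[
p_t(x,y)=\sum_je^{-t\lambda_j}\phi_j(x)\phi_j(y);
\]
the convergence is part of Proposition \ref{series} below.

\subsection{Frozen coefficients}

Let $y\in M_a$ and work in the chart $Q_a$. Write $|\xi|_y^2=g_{ij}(y)\xi^i\xi^j$. Let $y^*$ be the reflection of $y$ in $\{x_d=0\}$ which is orthogonal for this norm. Define
\[
K_t(x,y)=(4\pi t)^{-d/2}\Big(e^{-|x-y|_y^2/4t}\pm e^{-|x-y^*|_y^2/4t}\Big),\qquad E_t(x,y)=\chi_a(x)K_t(x,y),
\]
with the minus sign in the Dirichlet case and the plus sign in the Neumann case. We extend $E_t(\cdot,y)$ by zero to $M$. All derivatives below act on $x$.

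We have $\partial_tK_t=g^{ij}(y)\partial_i\partial_jK_t$. On $\{x_d=0\}$ we have $K_t=0$ in the Dirichlet case and $g^{dj}(y)\partial_jK_t=0$ in the Neumann case. In particular, $E_t(\cdot,y)$ belongs to the form domain. Define a signed measure in $x$ by
\begin{align}\label{defR}
R_t(dx,y)={}&\Big\{\rho(x)\big(g^{ij}(x)-g^{ij}(y)\big)\partial_i\partial_jE_t+\rho(x)\big[g^{ij}(y)\partial_i\partial_j,\chi_a\big]K_t\\
&\quad+\partial_i(\rho g^{ij})(x)\,\partial_jE_t-\rho(x)V(x)E_t\Big\}\,dx\nonumber\\
&+\rho(x)\Big\{\chi_a\big(g^{dj}(x)-g^{dj}(y)\big)\partial_jK_t+g^{dj}(x)(\partial_j\chi_a)K_t\Big\}\,dx'.\nonumber
\end{align}
Here $dx'$ is the Lebesgue measure on $Q_a\cap\{x_d=0\}$, and the last line is omitted in the Dirichlet case.

Let $\phi$ be a continuous element of the form domain. By Lemma \ref{grad}, the function $\rho g^{ij}\partial_jE_t$ is continuous and lies in $W^{1,1}(Q_a)$. Hence we may integrate by parts, and we obtain
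\begin{equation}\label{weak}
\int_M\phi\,\partial_tE_t(\cdot,y)\,d\mu+\mathfrak h\big(\phi,E_t(\cdot,y)\big)=-\int_M\phi(x)\,R_t(dx,y).
\end{equation}
Furthermore,
\begin{equation}\label{initial}
\int_M\phi\,E_t(\cdot,y)\,d\mu\to\phi(y),\quad t\to0^+,
\end{equation}
for every $y\in M$. In the Dirichlet case both sides vanish when $y\in\partial M$.

To estimate $R_t$, we introduce the measures
\[
\nu_1=\mu,\qquad \nu_2=\sum_{a,i,j}\big|\nabla(\rho g^{ij})\big|\,dx|_{Q_a},\qquad \nu_3=|V|\mu,\qquad \nu_4=\sum_adx'|_{Q_a}
\]
and the exponents
\[
\beta_1=0,\qquad\beta_2=\tfrac12-\varepsilon,\qquad\beta_3=1-\varepsilon,\qquad\beta_4=\tfrac12.
\]
Lemma \ref{grad} and $(II)$ give $\nu_l(B(x,r))\leq Cr^{d-2\beta_l}$ for $r\leq1$. For a small fixed $c_*>0$ put
\[
\gamma_t(x,y)=t^{-d/2}e^{-c_*|x-y|^2/t},\quad x,y\in\RR^D.
\]
Covering $\RR^D$ by cubes of side $\sqrt t$, we infer
\begin{equation}\label{mass}
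\int\gamma_t(z,y)\,\nu_l(dz)\leq Ct^{-\beta_l},\quad y\in\RR^D,\ 0<t\leq1.
\end{equation}

We call \emph{elementary} a function of the form $t^{m/2}f(x,y)e^{-\Phi(x,y)/t}$, where $m\in\ZZ$ and $f$ and $\Phi\geq0$ are subanalytic on $M\times M$. An \emph{elementary measure} is such a function multiplied by $dx$ or $dx'$ on one of the boxes.

\begin{lemma}\label{pieces}
Let $c_*$ be small enough and $0<t\leq1$. Then $E_t$ is a finite sum of elementary functions, each bounded by $C\gamma_t$. Moreover, $R_t$ is a finite sum of elementary measures $S_t$, each of which satisfies
\begin{equation}\label{boundS}
|S_t|(dx,y)\leq C\gamma_t(x,y)\sum_{l=1}^4t^{\varepsilon-1+\beta_l}\,\nu_l(dx).
\end{equation}
\end{lemma}

\begin{proof}
Carry out the differentiations of the cut-offs and of the two Gaussians in \eqref{defR}, keeping the differences $g^{ij}(x)-g^{ij}(y)$ intact. By $(S.1)$, all the resulting terms are elementary.

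The points $x$ and $y$ lie on the same side of $\{x_d=0\}$, so $|x-y^*|_y\geq|x-y|_y\geq c|x-y|$. Hence each term in a derivative of order $k$ of either Gaussian is bounded by $Ct^{-(d+k)/2}e^{-c|x-y|^2/t}$. At the price of a smaller $c$, a factor $g^{ij}(x)-g^{ij}(y)$ gains $t^\varepsilon$. A derivative of $\chi_a$ gains any power of $t$, because it is supported at a positive distance from $M_a$.

Consequently, the first line of \eqref{defR} is bounded by $Ct^{\varepsilon-1}\gamma_t\nu_1$. The two terms of the second line are bounded by $Ct^{-1/2}\gamma_t\nu_2$ and $C\gamma_t\nu_3$. The third line is bounded by $Ct^{\varepsilon-1/2}\gamma_t\nu_4$. These are the four summands in \eqref{boundS}.
\end{proof}

\subsection{The iteration}

For a function $F_t(x,y)$ and a measure $S_t(dz,y)$ put
\[
(F*S)_t(x,y)=\int_0^t\int_MF_{t-s}(x,z)\,S_s(dz,y)\,ds.
\]

\begin{lemma}\label{conv}
Assume that $|F_t|\leq t^b\gamma_t$ for $0<t\leq1$, where $b\geq0$, and that $S$ satisfies \eqref{boundS}. Then
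\[
(|F|*|S|)_t\leq C\,\mathrm B(b+\varepsilon,\varepsilon)\,t^{b+\varepsilon}\gamma_t,\quad0<t\leq1,
\]
with $C$ independent of $b$.
\end{lemma}

\begin{proof}
Completing the square gives
\[
\gamma_{t-s}(x,z)\gamma_s(z,y)=\gamma_t(x,y)\gamma_\tau(z,m),\qquad\tau=\frac{s(t-s)}t,\quad m=\frac{sx+(t-s)y}t.
\]
By \eqref{mass}, the $l$-th summand of \eqref{boundS} therefore contributes at most $C\gamma_t(x,y)$ times
\[
\int_0^t(t-s)^bs^{\varepsilon-1+\beta_l}\tau^{-\beta_l}\,ds=t^{b+\varepsilon}\,\mathrm B(b+1-\beta_l,\varepsilon).
\]
Since $1-\beta_l\geq\varepsilon$, the claim follows.
\end{proof}

Define $E^{(0)}=E$ and $E^{(k+1)}=E^{(k)}*R$. By induction, Lemma \ref{conv} yields
\begin{equation}\label{boundE}
|E^{(k)}_t(x,y)|\leq\frac{C^{k+1}t^{k\varepsilon}}{\Gamma((k+1)\varepsilon)}\,\gamma_t(x,y),\quad0<t\leq1.
\end{equation}

\begin{proposition}\label{series}
For each $t>0$, the series defining $p_t$ converges absolutely and uniformly on $M\times M$. For $0<t\leq1$ we have $|p_t|\leq Ct^{-d/2}$ and
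\begin{equation}\label{double}
p_{2t}(x,y)=\sum_{k,l=0}^\infty\int_ME^{(k)}_t(z,x)E^{(l)}_t(z,y)\,d\mu(z),\quad x,y\in M.
\end{equation}
\end{proposition}

\begin{proof}
Let $\phi=\phi_j$, $\lambda=\lambda_j$ and $u_t(y)=\int\phi\,E_t(\cdot,y)\,d\mu$. By \eqref{weak},
\[
\partial_tu_t(y)+\lambda u_t(y)=-\int\phi(x)\,R_t(dx,y).
\]
By \eqref{mass} and \eqref{boundS}, the total variation of $R_t(\cdot,y)$ is at most $Ct^{\varepsilon-1}$. Using \eqref{initial}, we conclude that $w_t=e^{-t\lambda}\phi$ satisfies
\[
w_t(y)=u_t(y)+\int_0^t\int_Mw_{t-s}(z)\,R_s(dz,y)\,ds,\quad y\in M,\ 0<t\leq1.
\]
We iterate this identity. As $w$ is bounded, the remainder after $k$ steps is at most $C^k\sup|w|/\Gamma(1+k\varepsilon)$, which tends to zero. Thus, with $\tilde p_t=\sum_kE^{(k)}_t$,
\[
e^{-t\lambda_j}\phi_j(y)=\int_M\phi_j(z)\,\tilde p_t(z,y)\,d\mu(z),\quad y\in M.
\]
By \eqref{boundE}, $|\tilde p_t|\leq C\gamma_t$. Parseval's identity now gives \eqref{double}, together with $\sum_je^{-2t\lambda_j}\phi_j(y)^2\leq Ct^{-d/2}$. The remaining claims follow from this bound, the Cauchy--Schwarz inequality and $\lambda_j\to\infty$.
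\end{proof}

\section{Complex powers of operators with subanalytic coefficients}\label{sec4}

\subsection{Statement of the main result}

When we speak of complex powers we assume that $\lambda_1>0$, which can always be achieved by adding a constant to $V$. The kernel of $P^{-z}$ is then
\[
P^{-z}(x,y)=\sum_j\lambda_j^{-z}\phi_j(x)\phi_j(y).
\]

\begin{theorem}\label{main}
Let $M$ be a compact subanalytic $\mathcal C^1$ manifold of dimension $d$ with possibly empty boundary. Let $g$ and $V$ satisfy $(I)$ and $(II)$, and let $P$ be the Dirichlet or the Neumann realisation of $-\Delta_g+V$. Let $W\subseteq\RR^m$, $f\in L^1(W)$ and $\pi_1,\pi_2:W\to M$ be subanalytic. Then the following statements hold.
\begin{itemize}
\item[$(i)$] The function
\[
\Theta(t)=\int_Wf(w)\,p_t(\pi_1w,\pi_2w)\,dw
\]
has a rational expansion $\Theta(t)\sim\sum_jt^{r_j}Q_j(\log t)$ with $r_0\geq-d/2$.
\item[$(ii)$] If $\lambda_1>0$, the function
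\[
\zeta(z)=\int_Wf(w)\,P^{-z}(\pi_1w,\pi_2w)\,dw,\quad\operatorname{Re}z>d/2,
\]
extends meromorphically to $\CC$. The poles of $\Gamma(z)\zeta(z)$ are the rational points $-r_j$ with $Q_j\neq0$, and they have order $1+\deg Q_j$.
\item[$(iii)$] In particular, $\Tr e^{-tP}$ has a rational expansion and, if $\lambda_1>0$, $\Tr P^{-z}$ is meromorphic on $\CC$. The same holds for $\int_Mp_t(x,\sigma x)\,d\mu(x)$ with $\sigma:M\to M$ subanalytic, for $\iint p_t\,d\mu\,d\mu$, for $p_t(x,x)$ at each $x\in M$, and for the corresponding expressions in $P^{-z}$.
\end{itemize}
\end{theorem}

\begin{corollary}
Let $\Omega\subseteq\RR^d$ be a bounded subanalytic domain with $\mathcal C^1$ boundary. The heat traces of the Dirichlet and Neumann Laplacians of $\Omega$ have rational expansions, and their spectral zeta functions are meromorphic on $\CC$.
\end{corollary}

\subsection{Proof of Theorem \ref{main}}

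By Proposition \ref{series}, we have $\Theta(2t)=\sum_{k,l}\Theta_{k,l}(t)$ for $0<t\leq1$, where
\[
\Theta_{k,l}(t)=\int_W\int_Mf(w)\,E^{(k)}_t(z,\pi_1w)\,E^{(l)}_t(z,\pi_2w)\,d\mu(z)\,dw.
\]
The estimate \eqref{boundE} shows that, for every $n\geq0$,
\begin{equation}\label{tail}
\sum_{k+l\geq n}|\Theta_{k,l}(t)|\leq C_nt^{n\varepsilon-d/2}.
\end{equation}
Hence it is enough to prove that each $\Theta_{k,l}$ has a rational expansion.

Let $\Sigma_k$ be the simplex of all $(\sigma_0,\dots,\sigma_k)$ with $\sigma_j>0$ and $\sum_j\sigma_j=1$. Rescaling the time variables, we have
\[
E^{(k)}_t(z,y)=t^k\int_{\Sigma_k}\int_{M^k}E_{t\sigma_0}(z,x_1)R_{t\sigma_1}(dx_1,x_2)\cdots R_{t\sigma_k}(dx_k,y)\,d\sigma_1\cdots d\sigma_k.
\]
Insert this formula, and the analogous one for $E^{(l)}_t$, into $\Theta_{k,l}$. Split every factor into the elementary terms of Lemma \ref{pieces}, and split the integral in $z$ over the sets $M_a$. An elementary function evaluated at time $t\sigma_j$ equals
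\[
t^{m/2}\cdot\sigma_j^{m/2}f(x,y)\cdot\exp\Big(-\frac1t\cdot\frac{\Phi(x,y)}{\sigma_j}\Big).
\]
Therefore $\Theta_{k,l}(t)$ is a finite sum of integrals
\begin{equation}\label{form}
t^{\tilde m/2}\int\tilde f(X)\,e^{-\tilde\Phi(X)/t}\,dX,\qquad\tilde m\in\ZZ.
\end{equation}
Here $X$ collects $w$, the points of the two simplices and the coordinates of all the intermediate points. The functions $\tilde f$ and $\tilde\Phi\geq0$ do not depend on $t$, and they are subanalytic by $(S.1)$.

Each elementary term satisfies the bounds of Lemma \ref{pieces} on its own. So repeated use of Lemma \ref{conv} shows that each integral \eqref{form} converges absolutely for $0<t\leq1$. This justifies the splitting and gives $\tilde fe^{-\tilde\Phi}\in L^1$. By Lemma \ref{laplace}, \eqref{form} has a rational expansion. This proves $(i)$; the bound $r_0\geq-d/2$ is \eqref{tail} with $n=0$.

Assume that $\lambda_1>0$. By Proposition \ref{series}, the sum $\sum_je^{-t\lambda_j}|\phi_j(x)\phi_j(y)|$ is at most $Ct^{-d/2}$ for $t\leq1$ and at most $Ce^{-t\lambda_1}$ for $t\geq1$. Hence
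\[
\Gamma(z)\zeta(z)=\int_0^\infty t^{z-1}\Theta(t)\,dt,\quad\operatorname{Re}z>d/2,
\]
and this differs from $\mathcal M\Theta(z)$ by an entire function. Thus $(ii)$ follows from the discussion of \eqref{mellin}.

For the traces in $(iii)$, take $W=M_a$, $f=\rho$, $\pi_1x=x$ and $\pi_2x=\sigma x$, and sum over $a$. For the double integral take $W=M_a\times M_b$ and $f=\rho\otimes\rho$. For $p_t(x,x)$ take constant maps. The proof is complete. \qed

\section{Application: Many-body Coulomb Hamiltonians}\label{sec5}

Let $\Lambda\subseteq\RR^3$ be a lattice and $\TT=\RR^3/\Lambda$. The heat kernel and the Coulomb potential of $\TT$ are
\[
\theta_t(x)=\sum_{\ell\in\Lambda}(4\pi t)^{-3/2}e^{-|x-\ell|^2/4t},\qquad G(x)=4\pi\int_0^\infty\big(\theta_\alpha(x)-|\TT|^{-1}\big)\,d\alpha.
\]
The function $G$ is even, has mean zero and is analytic off $\Lambda$. Moreover, $G(x)-|x|^{-1}$ is analytic near $0$.

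Fix distinct points $y_a\in\TT$ and real charges $Z_a$, finitely many of each. We consider the operator
\[
P=-\Delta+V,\qquad V(x)=\sum_{1\leq i<j\leq N}G(x_i-x_j)-\sum_{i=1}^N\sum_aZ_aG(x_i-y_a),
\]
on $\TT^N$. We abbreviate $V=\sum_eq_eG(L_ex)$. For $e=(i,j)$ we have $L_ex=x_i-x_j$ and $q_e=1$, and for $e=(i,a)$ we have $L_ex=x_i-y_a$ and $q_e=-Z_a$.

Let $\mathcal Z(t)$ be the trace of $e^{-tP}$ on the space $\bigwedge^NL^2(\TT;\CC^\varkappa)$ of $N$ fermions with $\varkappa$ spin states. If $c(\sigma)$ is the number of cycles of the permutation $\sigma$, then
\begin{equation}\label{perm}
\mathcal Z(t)=\frac1{N!}\sum_\sigma\operatorname{sgn}(\sigma)\,\varkappa^{c(\sigma)}T_\sigma(t),\qquad T_\sigma(t)=\int_{\TT^N}p_t(x,\sigma x)\,dx.
\end{equation}
The torus $\TT^N$ is a compact analytic submanifold of a Euclidean space, and $V$ satisfies $(II)$ with $\delta=1$. Hence Theorem \ref{main} shows that each $T_\sigma$ has a rational expansion. The goal of this section is the following more precise result.

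\begin{theorem}\label{coulomb}
For every $N\geq1$ there are polynomials $Q_j$ such that
\[
\mathcal Z(t)\sim\frac{(\varkappa|\TT|)^N}{N!\,(4\pi t)^{3N/2}}\sum_{j=0}^\infty t^{j/2}Q_j(\log t).
\]
Here $Q_0=1$, the polynomials $Q_1,\dots,Q_5$ are constant, and
\[
Q_6(\log t)=\frac{\pi}{3|\TT|}\Big(\binom N2-N\sum_aZ_a^3\Big)\log t+\mathrm{const}.
\]
For every large $E$, the function $\Tr(P+E)^{-z}$, taken on the fermionic space, is meromorphic on $\CC$, with poles only in $\frac12\ZZ$.
\end{theorem}

\begin{remark}
For fixed $\Lambda$ and $\varkappa$, the spectrum thus determines $N$ and $\sum_aZ_a^3$. For $N=2$ the first logarithm multiplies $t^0$. Hence the zeta function has residue
\[
\frac{\varkappa^2|\TT|}{384\pi^2}\Big(2\sum_aZ_a^3-1\Big)
\]
at $z=0$. For helium, where $\varkappa=Z_1=2$, this is $5|\TT|/(32\pi^2)\neq0$.
\end{remark}

\begin{remark}
Theorem \ref{main} also gives a rational expansion for electrons in a rectangular box, with the exact potential $1/|x|$ and with Dirichlet or Neumann conditions. Extend $V$ evenly to the torus obtained by doubling each side. The operator in the box is the restriction of the periodic one to the functions that are odd, respectively even, in every coordinate. Its heat trace is therefore a finite linear combination of the integrals in Theorem \ref{main} $(iii)$.
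\end{remark}

\subsection{Estimates for Brownian bridges}

The Feynman--Kac formula for potentials in the Kato class (see \cite{Simon}) reads
\begin{equation}\label{FK}
p_t(x,y)=\sum_{\ell\in\Lambda^N}(4\pi t)^{-3N/2}e^{-|y+\ell-x|^2/4t}\,\EE\,e^{-A},
\end{equation}
where
\[
A=\sum_eq_eA_e,\qquad A_e=\int_0^tG(L_e\omega_s)\,ds.
\]
Here $\omega$ is the Brownian bridge in $\RR^{3N}$, with generator $\Delta$, which goes from $x$ to $y+\ell$ in time $t$. We write $\|\cdot\|_k$ for the $L^k$ norm with respect to the bridge. The first part of the next lemma is proved by the familiar argument of Khas'minskii.

\begin{lemma}\label{bridge}
Let $0<t\leq1$.
\begin{itemize}
\item[$(i)$] For each $\lambda>0$ and arbitrary endpoints,
\[
\EE\exp\Big(\lambda t^{-1/2}\int_0^t|G(L_e\omega_s)|\,ds\Big)\leq C_\lambda.
\]
\item[$(ii)$] Let both endpoints equal $x$, and put $r_e=\operatorname{dist}(L_ex,\Lambda)$. Then, for every $k\geq1$,
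\[
\|A_e\|_k\leq\frac{C_kt}{r_e+\sqrt t},\qquad\text{and}\qquad\Big\|A_e-\frac t{r_e}\Big\|_k\leq C_k\Big(t+\frac{t^{3/2}}{r_e^2}\Big)\quad\text{if }r_e\geq\sqrt t.
\]
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Let $s'<s\leq t/2$. Given the path up to time $s'$, the vector $L_e\omega_s$ is Gaussian with variance between $s-s'$ and $4$ in each coordinate. So the conditional mean of $|G(L_e\omega_s)|$ is at most $C(s-s')^{-1/2}$. Integrating over ordered times gives
\[
\EE\Big(\int_0^{t/2}|G(L_e\omega_s)|\,ds\Big)^k\leq\frac{k!\,(C\sqrt t)^k}{\Gamma(1+k/2)}.
\]
By time reversal the same holds on $[t/2,t]$. Sum the exponential series and apply the Cauchy--Schwarz inequality.

$(ii)$ By $(i)$, $\|A_e\|_k\leq C_k\sqrt t$, which suffices for $r_e\leq\sqrt t$. Let $r_e\geq\sqrt t$ and put $m=\sup_s|L_e\omega_s-L_ex|$. On the event $\{m\leq r_e/2\}$ we have
\[
|A_e-t/r_e|\leq Ct(1+m/r_e^2),
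\]
and $\|m\|_k\leq C_k\sqrt t$. The complementary event has probability at most $Ce^{-cr_e^2/t}$. By the Cauchy--Schwarz inequality, it contributes at most $C_k\sqrt t\,e^{-c_kr_e^2/t}\leq C_kt^{3/2}/r_e^2$. This proves the second estimate. The first one follows, because $r_e$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{coulomb}}

The proof has three parts. The statement on the zeta function follows from the expansion, as in Theorem \ref{main} $(ii)$.

\subsubsection{The exponents are half-integers}

Since $T_\sigma$ has a rational expansion, it is enough to show that the poles of $\mathcal MT_\sigma$ lie in $\frac12\ZZ$. Expand $e^{-A}$ in \eqref{FK}. By Lemma \ref{bridge} $(i)$, for every $n$,
\[
T_\sigma(t)=\sum_{k<n}(-1)^kI_k(t)+O\big(t^{(n-3N)/2}\big),
\]
where
\[
I_k(t)=\int_{s_0+\dots+s_k=t}\int_{(\TT^N)^{k+1}}\prod_{j=0}^k\prod_{i=1}^N\theta_{s_j}\big(x_i^{(j+1)}-x_i^{(j)}\big)\prod_{j=1}^kV\big(x^{(j)}\big)\,dX\,ds,
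\]
with $X=(x^{(0)},\dots,x^{(k)})$ and $x^{(k+1)}=\sigma x^{(0)}$. The Mellin transform of the remainder is holomorphic for $\operatorname{Re}z>(3N-n)/2$. Thus it suffices to continue each $\mathcal MI_k$ meromorphically, with poles in $\frac12\ZZ$. We use the sectors of Hepp \cite{Hepp}, as in analytic renormalisation \cite{Speer}.

Write $G$ as $4\pi\int_0^1\theta_\alpha\,d\alpha$ plus a smooth function. Then $\mathcal MI_k(z)$ is a finite sum of integrals
\begin{equation}\label{graph}
\int_{[0,1]^r}t^{z-1}\eta(t)\int h(X)\prod_\nu\theta_{a_{i(\nu)}}(\ell_\nu X)\,dX\,da,\qquad t=s_0+\dots+s_k.
\end{equation}
Here $a=(a_1,\dots,a_r)$ lists the $s_j$ and the parameters $\alpha$, the $\ell_\nu$ are affine maps into $\TT$, and $h$ is smooth. We have $0\leq\int_0^1\theta_\alpha\,d\alpha\leq C(|G|+1)$. So, by Lemma \ref{bridge} $(i)$, these integrals converge absolutely for large $\operatorname{Re}z$.

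By a partition of unity we may assume that $h$ is supported in a small neighbourhood of a point, which we take as the origin of the coordinates $X$. If $\ell_\nu(0)\neq0$ in $\TT$, the corresponding factor is smooth in $(X,a)$ up to the boundary of the cube. Otherwise $\ell_\nu$ is linear, and the factor is such a smooth function times $a_{i(\nu)}^{-3/2}\exp(-|\ell_\nu X|^2/4a_{i(\nu)})$. We absorb all the smooth factors into $h$ and keep only the Gaussians.

Split the cube according to the order of the parameters. After renumbering, $a_1\leq\dots\leq a_r$, and we substitute
\[
\sqrt{a_i}=u_iu_{i+1}\cdots u_r,\quad u\in[0,1]^r.
\]
Go through the scalar components of the $\ell_\nu$ in the order of increasing $i(\nu)$, and retain those which are linearly independent of the previous ones. This gives linear forms $Y_1,\dots,Y_n$, with indices $i_1\leq\dots\leq i_n$. Every component with index $i$ is a linear combination of those $Y_j$ for which $i_j\leq i$. Complete the $Y_j$ to a linear coordinate system and put $Y_j=\sqrt{a_{i_j}}\,\xi_j$. Then
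\[
\sum_\nu|\ell_\nu X|^2/a_{i(\nu)}
\]
becomes a quadratic form in $\xi$. Its coefficients are polynomials in $u$, and it is bounded below by $|\xi|^2$. Differentiating under the integral sign, we see that the inner integral in \eqref{graph} is a monomial in $u$ with integer exponents, times a smooth function on $[0,1]^r$.

If $a_i$ is the largest of the $s_j$, then $t=(u_i\cdots u_r)^2v(u)$ with a polynomial $v\geq1$. Hence the contribution of the sector has the form
\[
\int_{[0,1]^r}(u_i\cdots u_r)^{2z}\,v(u)^z\,u^\beta\,\Psi(u)\,du,\qquad\beta\in\ZZ^r,\quad\Psi\in\mathcal C^\infty([0,1]^r).
\]
This integral converges absolutely for large $\operatorname{Re}z$. If $\beta_l<0$ for some $l<i$, this forces $\Psi$ to vanish to order $-\beta_l$ on $\{u_l=0\}$. So we may assume that $\beta_l\geq0$ for $l<i$. Repeated integration by parts in $u_i,\dots,u_r$ now gives a meromorphic continuation to $\CC$, with poles only where $2z\in\ZZ$.

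\subsubsection{The exchange terms}

Put $\mathcal N(t)=|\TT|^N(4\pi t)^{-3N/2}$. We show that, for $\sigma\neq\mathrm{id}$, the quotient $T_\sigma/\mathcal N$ is a polynomial in $\sqrt t$ without constant term, up to $O(t^3)$.

By Lemma \ref{bridge} $(i)$, $p_t$ is bounded by a constant times the free heat kernel. Hence $T_\sigma=O(t^{-3c(\sigma)/2})$, and $T_\sigma/\mathcal N=O(t^3)$ when $c(\sigma)\leq N-2$.

There remain the transpositions, and we may take $\sigma=(1\,2)$. Substitute $x_2=x_1+\sqrt t\,v$ in \eqref{FK}. Up to exponentially small terms,
\[
T_\sigma/\mathcal N=(2\pi t)^{3/2}|\TT|^{-1}\big\langle e^{-A}\big\rangle.
\]
Here $\langle\cdot\rangle$ averages over the bridges, over a standard Gaussian vector $v\in\RR^3$ and over uniformly distributed $x_1,x_3,\dots,x_N$. The $L^2$ norms in the next paragraph refer to this average.

If $e\neq(1,2)$, then $L_e\omega_s$ is uniformly distributed on $\TT$ for each $s$. Since $G\in L^2(\TT)$ has mean zero, $\langle A_e\rangle=0$ and $A_e=O(t)$ in $L^2$. If $e=(1,2)$, then $L_e\omega_{ts}=\sqrt t\,b_s$, where the law of the process $b$ does not depend on $t$. Each $b_s$ is a standard Gaussian vector, its variance being $(1-2s)^2+4s(1-s)=1$. Let $c_0$ be the value of $G(x)-|x|^{-1}$ at $0$. By Minkowski's inequality,
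\[
A_{(1,2)}=\sqrt t\,\xi+c_0t+O(t^{3/2})\quad\text{in }L^2,\qquad\xi=\int_0^1|b_s|^{-1}\,ds\in L^2.
\]
Lemma \ref{bridge} $(i)$ gives $\langle|A|^3e^{|A|}\rangle=O(t^{3/2})$. Therefore
\[
\big\langle e^{-A}\big\rangle=1-\sqrt t\,\langle\xi\rangle+t\big(\tfrac12\langle\xi^2\rangle-c_0\big)+O(t^{3/2}),
\]
which proves the claim.

\subsubsection{The direct term}

Up to exponentially small terms, $T_{\mathrm{id}}/\mathcal N=\langle e^{-A}\rangle$. Now $\langle\cdot\rangle$ averages over a uniformly distributed $x\in\TT^N$ and over the bridges from $x$ to $x$. By Lemma \ref{bridge} and the Cauchy--Schwarz inequality,
\[
\big\langle A^4e^{|A|}\big\rangle\leq C\sum_e\big\langle t^4(r_e+\sqrt t)^{-4}\big\rangle=O(t^{7/2}).
\]
Thus we need only the first three moments of $A$. The first one vanishes, because $G$ has mean zero.

Call $e$ and $e'$ \emph{linked} if $e=e'$, or if $e=(i,a)$ and $e'=(i,a')$ with the same electron $i$. If they are not linked, then $L_ex$ and $L_{e'}x$ are independent and uniformly distributed, so $\langle A_eA_{e'}\rangle=0$. If they are linked, then
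\[
\langle A_eA_{e'}\rangle=\frac{t^2}{|\TT|}\int_0^1\int_0^1\EE\,(G*G)\big(y+\sqrt t\,w_{s,s'}\big)\,ds\,ds'.
\]
Here $y$ is $0$ or $y_a-y_{a'}$, and $w_{s,s'}$ is a centred Gaussian vector of bounded variance whose law does not depend on $t$. The function $G*G$ is continuous and satisfies $-\Delta(G*G)=4\pi G$. So it is smooth off $\Lambda$, and $G*G+2\pi|x|$ is smooth near $0$. By Taylor's formula there are constants $c_1,c_2$ such that
\[
\langle A^2\rangle=c_1t^2+c_2t^{5/2}+O(t^3).
\]

We turn to the third moment. For $e\neq e'$ we have $\langle r_e^{-2}r_{e'}^{-1}\rangle<\infty$, since the two factors are either independent or have disjoint singular sets. By the inequality of the means, also $\langle(r_er_{e'}r_{e''})^{-1}\rangle<\infty$ unless $e=e'=e''$. Hence Lemma \ref{bridge} $(ii)$ and H\"older's inequality give
\[
\langle A^3\rangle=\sum_eq_e^3\langle A_e^3\rangle+O(t^3).
\]
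The region $r_e\leq\sqrt t$ contributes $O(t^3)$ to $\langle A_e^3\rangle$. In the region $r_e\geq\sqrt t$, Lemma \ref{bridge} $(ii)$ yields
\[
\EE A_e^3=t^3\Big(r_e^{-3}+O\big(r_e^{-2}+\sqrt t\,r_e^{-4}\big)\Big).
\]
Since $L_ex$ is uniformly distributed on $\TT$, we obtain
\[
\langle A_e^3\rangle=-2\pi|\TT|^{-1}t^3\log t+O(t^3).
\]
Altogether,
\[
\frac{T_{\mathrm{id}}(t)}{\mathcal N(t)}=1+\frac{c_1}2t^2+\frac{c_2}2t^{5/2}+\frac\pi{3|\TT|}\sum_eq_e^3\;t^3\log t+O(t^3),
\]
where $\sum_eq_e^3=\binom N2-N\sum_aZ_a^3$. Inserting this and the exchange terms into \eqref{perm}, we obtain the stated form of $Q_0,\dots,Q_6$. This completes the proof of Theorem \ref{coulomb}. \qed

\end{document}
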